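\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,bm,hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\bm{e}}
\newcommand{\ee}{\bm{e}\bm{e}^{\rm T}}
\newcommand{\Id}{{\bf I}}
\newcommand{\p}{\partial}
\newcommand{\St}{{\rm St}}
\newcommand{\SB}{{\rm SB}}
\newcommand{\RF}{{\rm RF}}
\newcommand{\KR}{{\rm KR}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
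\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Justification and error analysis for dynamic slender body theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Slender body theory is used to compute the motion of flexible fibers in a viscous fluid, but the existing comparisons with three-dimensional Stokes flow concern fibers of fixed shape. We justify the theory for a closed, inextensible elastic fiber of radius $\epsilon$ that deforms in time. The reference problem is the slender body free boundary problem, in which the Stokes equations hold exactly outside the moving fiber. For small $\epsilon$ we show that its solution exists, with bounds independent of $\epsilon$ and of time, for as long as the fiber stays a prescribed distance from self-contact. Up to the first self-contact of the limiting curve, the solution is approximated by resistive force theory with error $O(|\log\epsilon|^{-1})$ and by regularized nonlocal slender body theory with error $O(\epsilon|\log\epsilon|^{1/2})$. If the initial bending energy is below that of the figure-eight elastica, then for small $\epsilon$ the solution is global, it converges exponentially to a circle, and both error estimates hold uniformly for all time. The proofs treat the viscous dissipation as a metric on the space of centerlines and control this metric uniformly in $\epsilon$.
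\end{abstract}

\tableofcontents

\section{Introduction}
Flagella, microtubules and the fibers of a suspension bend as they move, and the flow they create acts back on their shape \cite{LP,Shelley}. Simulations of these systems seldom resolve the surface of the fiber. They keep only its centerline, and replace the fluid by a formula for the velocity of the centerline in terms of the force per unit length. Two formulas are in common use. Resistive force theory \cite{GH} is local and keeps the leading logarithm in the fiber radius $\epsilon$. The slender body theory of Keller and Rubinow \cite{KR} and Johnson \cite{J} also accounts for the interaction between distant parts of the fiber, and is the basis of the numerical methods of Shelley and Ueda \cite{SU} and Tornberg and Shelley \cite{TS}.

Mori, Ohm and Spirn \cite{MOS} identified the Stokes boundary value problem that these formulas approximate, and bounded the error in the fiber velocity by $\epsilon|\log\epsilon|^{3/2}$. This estimate concerns one fixed shape, as do its later versions for free ends \cite{MOSfree}, rigid fibers \cite{MOrigid} and the inverse problem \cite{MOinv}. It was intended as a first step toward the question that matters in applications: does a fiber evolved by slender body theory stay close to a fiber evolved by Stokes flow?

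For rigid filaments, the limit of the dynamics as $\epsilon\to0$ was found by H\"ofer, Prange and Sueur \cite{HPS}. For flexible fibers, the resistive force evolution is well understood \cite{MOswim,AO}, but much less is known about the Stokes evolution. Ohm extracted the principal part of the force-to-velocity map \cite{Oangle,Ofree} and proved local well-posedness of the free boundary problem in H\"older spaces, for a time depending on $\epsilon$ \cite{OFBP}. The work closest to ours is \cite{Omodel}. There the Stokes problem is replaced by the Fourier multipliers of a straight cylinder, and the resulting model is shown to be globally well-posed in $H^2$ and to converge to resistive force theory at the rate $|\log\epsilon|^{-1/2}$ in $L^\infty_tH^2_s$. That paper lists global existence and convergence to equilibrium for the actual free boundary problem as open, and suggests that solutions should persist while their large-scale geometry is under control. To our knowledge, the actual evolution of a flexible fiber has not been rigorously compared with any form of slender body theory.

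In this paper we make that comparison, for both the local and the nonlocal theory. For small $\epsilon$, we also confirm that an approach to self-contact is the only obstruction to global existence, and we prove global existence and convergence to equilibrium for an explicit class of large data.

\subsection{Fiber geometry}
Let $\T=\R/\Z$ and $\lambda=|\log\epsilon|$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the inner product and norm of $L^2(\T)$. A numerical subscript always denotes a Sobolev index:
\[ \|v\|_m^2=\|v\|_{H^m(\T)}^2=\sum_{n\in\Z}(1+4\pi^2n^2)^m|\widehat v(n)|^2 . \]
Centerlines belong to
\[ \cC=\{X\in H^2(\T;\R^3):|X_s|=1\}, \]
and have tangent $\be=X_s$ and curvature $\kappa=|X_{ss}|$. The distance from self-contact is measured by the chord-arc constant
\[ c_\Gamma(X)=\inf_{s\ne s'}\frac{|X(s)-X(s')|}{|s-s'|}, \]
where $|s-s'|$ is the distance in $\T$. It is positive exactly when $X$ is embedded, and
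\begin{equation}\label{chord}
|c_\Gamma(X)-c_\Gamma(Y)|\le\|X_s-Y_s\|_{L^\infty}\le2\|X-Y\|_2 .
\end{equation}
For $B>0$ and $c\ge0$ we set
\[ \cK(B,c)=\{X\in\cC\cap H^3:\ \|X_s\|_2\le B,\ c_\Gamma(X)\ge c\}. \]
This set is closed in $H^2$, and its elements are $C^{2,1/2}$ curves with $\kappa\le2B$.

An embedded $C^2$ centerline has a tubular neighborhood with coordinates $x=X(s)+\rho\be_\rho(s,\theta)$, $\rho<r_{\max}$, where $\be_\rho$ is a unit normal and $r_{\max}$ depends only on a lower bound for $c_\Gamma$ and an upper bound for $\kappa$. With the normal frame of \cite[Lemma 1.1]{MOS}, and after decreasing $r_{\max}$,
\begin{equation}\label{coords}
dx\simeq\rho\,d\rho\,d\theta\,ds,\qquad |\nabla U|^2\simeq|\p_\rho U|^2+\rho^{-2}|\p_\theta U|^2+|\p_sU|^2 .
\end{equation}
For $\epsilon<r_{\max}/4$ the fiber is $\Sigma_\epsilon=\{\rho<\epsilon\}$, its surface is $\Gamma_\epsilon$, and the fluid occupies $\Omega_\epsilon=\R^3\setminus\overline{\Sigma_\epsilon}$. Constants, including those implied by $\lesssim$ and $\simeq$, never depend on $\epsilon$.

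\subsection{Slender body theory for a moving fiber}
Take the viscosity and the bending modulus equal to $1$. Given a force-to-velocity map $\cL[X]$, an inextensible Euler--Bernoulli fiber evolves by
\begin{equation}\label{evol}
\lambda X_t=\cL[X]f,\qquad f=-X_{ssss}+(\tau X_s)_s,\qquad |X_s|=1 .
\end{equation}
The tension $\tau$ is the Lagrange multiplier of the constraint. The variable $t$ is physical time multiplied by $\lambda$, so that the fiber relaxes in a time of order one.

Resistive force theory is the choice
\begin{equation}\label{LRF}
\cL^\RF[X]f=\frac{\lambda}{4\pi}(\Id+\ee)f,
\end{equation}
for which \eqref{evol} does not involve $\epsilon$. Writing $R=X(s)-X(s+r)$ and $\widehat R=R/|R|$, the Keller--Rubinow formula is
\begin{equation}\label{LKR}
\begin{aligned}
8\pi\cL^\KR[X]f(s)&=\big[\Id-3\ee+2\lambda(\Id+\ee)\big]f(s)\\
&\quad+\int_{-1/2}^{1/2}\bigg(\frac{\Id+\widehat R\widehat R^{\rm T}}{|R|}f(s+r)-\frac{\Id+\ee}{|r|}f(s)\bigg)dr,
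\end{aligned}
\end{equation}
with $\be=\be(s)$. This is the centerline velocity $\bm u^{\SB}_C$ of \cite{MOS}, because $\int_{-1/2}^{1/2}(\pi/|\sin\pi r|-1/|r|)\,dr=2\log(4/\pi)$. The operator \eqref{LKR} changes sign at wavenumbers of order $1/\epsilon$, so it must be regularized before it can be used in \eqref{evol} \cite{G,SU,TS}. We use the regularization of \cite{SU,TS}, with the local integral evaluated up to $O(\epsilon^2)$:
\begin{equation}\label{LSB}
8\pi\cL^\SB[X]f(s)=\big[\Id-3\ee+2\log\delta\,(\Id+\ee)\big]f(s)+\int_{-1/2}^{1/2}\frac{\Id+\widehat R\widehat R^{\rm T}}{\sqrt{|R|^2+\delta^2\epsilon^2}}f(s+r)\,dr .
\end{equation}
The parameter $\delta>\exp(1/2)$ is fixed throughout, and constants may depend on it. This is the range found for a straight fiber in \cite{MOinv}.

\subsection{Free boundary formulation and main results}
Let $D^{1,2}(\Omega_\epsilon)=\{U\in L^6:\nabla U\in L^2\}$ and $\cE(U)=\frac12(\nabla U+\nabla U^{\rm T})$. The slender body PDE of \cite{MOS} asks for $u\in D^{1,2}(\Omega_\epsilon)$ and $p\in L^2(\Omega_\epsilon)$ such that
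\begin{equation}\label{PDE}
\begin{gathered}
-\Delta u+\nabla p=0,\quad \dive u=0\quad\text{in }\Omega_\epsilon,\\
u|_{\Gamma_\epsilon}=v(s),\qquad \int_0^{2\pi}\big(2\cE(u)-p\Id\big)\bm n\,\mathcal J_\epsilon\,d\theta=f(s).
\end{gathered}
\end{equation}
Here $\bm n=-\be_\rho$, the surface element is $\mathcal J_\epsilon\,d\theta\,ds$, and the velocity $v$ is unknown but independent of $\theta$. For $f\in L^2(\T)$ there is a unique weak solution \cite[Theorem 1.2]{MOS}, and we set $\cL^\St[X]f=v$. Equation \eqref{evol} with $\cL=\cL^\St$ is the \emph{slender body free boundary problem} \cite{MOinv,OFBP}.

\begin{definition}[Strong solution]
A strong solution of \eqref{evol} on $[0,T]$ is a map $X\in H^1(0,T;H^2)\cap L^\infty(0,T;H^3)$ with the following properties. For every $t$, $X(t)\in\cC$ and $\cL[X(t)]$ is defined. For almost every $t$, $X(t)\in H^4$ and \eqref{evol} holds with some $\tau(t)\in H^1$. The dissipation rate $\ip f{X_t}$ is essentially bounded. On $[0,\infty)$ we require this for every finite $T$.
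\end{definition}

In the following statements $J$ ranges over the subintervals of length at most $1$ of the time interval in question.

\begin{theorem}[Well-posedness, uniformly in $\epsilon$]\label{thm_wp}
Given $R_0,c>0$, there exist $\epsilon_0,C>0$ with the following property. Let $0<\epsilon<\epsilon_0$, let $\cL$ be $\cL^\St$ or $\cL^\SB$, and let $X^{\rm in}\in\cC\cap H^4$ satisfy $\|X^{\rm in}_s\|_3\le R_0$ and $c_\Gamma(X^{\rm in})>c$. Then \eqref{evol} has a unique strong solution with $X(0)=X^{\rm in}$ on an interval $I$, where either
\begin{enumerate}
\item $I=[0,\infty)$ and $c_\Gamma(X(t))>c$ for all $t$, or
\item $I=[0,T]$ and $T$ is the first time at which $c_\Gamma(X(t))=c$.
\end{enumerate}
In both cases
\begin{equation}\label{unif}
\sup_{t\in I}\|X_s(t)\|_2+\sup_J\|X_t\|_{L^2(J;H^2)}\le C .
\end{equation}
\end{theorem}

For $X^{\rm in}\in\cC\cap H^4$, the resistive force evolution has a unique global strong solution $X^\RF$; see \cite{AO} or Lemma \ref{lem_RF} below. Nothing in \eqref{LRF} prevents this curve from passing through itself. Let $T_*\in[0,\infty]$ be the first time at which it is not embedded. We measure errors on $[0,T]$ by
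\[ \err_T(Z)=\sup_{0\le t\le T}\big(\|Z(t)\|+\|Z(t)\|_2^2\big)+\sup_J\|Z\|_{L^2(J;H^2)} . \]

\begin{theorem}[Dynamic error estimate]\label{thm_err}
Let $X^{\rm in}\in\cC\cap H^4$ be embedded and let $T<T_*$. There exist $\epsilon_0,C>0$, depending on $X^{\rm in}$ and $T$, such that for $0<\epsilon<\epsilon_0$ the strong solutions $X^\St$ and $X^\SB$ of \eqref{evol}, with $\cL=\cL^\St$ and $\cL=\cL^\SB$ and with initial value $X^{\rm in}$, exist on $[0,T]$ and satisfy
\begin{align}
\err_T(X^\St-X^\SB)&\le C\epsilon|\log\epsilon|^{1/2},\label{errSB}\\
\err_T(X^\St-X^\RF)&\le C|\log\epsilon|^{-1}.\label{errRF}
\end{align}
Both differences tend to zero in $C([0,T];C^2(\T))$.
\end{theorem}

Because time is rescaled by $\lambda$, the rate in \eqref{errSB} corresponds exactly to the static rate $\epsilon|\log\epsilon|^{3/2}$ of \cite{MOS}. No accuracy is lost in the evolution.

Let $C_8\approx112.439$ be the value of $\int\kappa^2ds$ for the figure-eight elastica of length $1$. The value for the circle is $4\pi^2\approx39.478$.

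\begin{theorem}[Global existence and accuracy for all time]\label{thm_glob}
Let $X^{\rm in}\in\cC\cap H^4$ satisfy $\int_\T\kappa^2\,ds<C_8$. More generally, suppose that $X^\RF(T_1)$ satisfies this inequality for some $0\le T_1<T_*$. There exist $\epsilon_0,C,\nu>0$, depending on $X^{\rm in}$, such that for $0<\epsilon<\epsilon_0$ the solutions $X^\St$ and $X^\SB$ are global and \eqref{errSB}, \eqref{errRF} hold with $T=\infty$. For each $X\in\{X^\St,X^\SB,X^\RF\}$ there is a once-covered round circle $X^\infty\in\cC$ such that
\[ \|X(t)-X^\infty\|_2\le C\exp(-\nu t),\qquad t\ge0 . \]
\end{theorem}

In particular, nonlocal slender body theory predicts the final position and orientation of the fiber to within $C\epsilon|\log\epsilon|^{1/2}$.

\begin{remark}
We do not describe the motion once strands come within a distance that vanishes with $\epsilon$. The second alternative of Theorem \ref{thm_wp} does occur. Under the first, the dissipation tends to zero along a sequence of times, and the compactness argument in Lemma \ref{lem_grad} gives an embedded closed elastica with the knot type of $X^{\rm in}$. Such a curve is an unknot or a torus knot \cite{LS}, so every other knot type must approach self-contact.
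\end{remark}

As in \cite{MOS}, the error estimate follows from stability and consistency. However, we work with the resistance $\lambda\cL^{-1}$ rather than with $\cL$. Each of the three evolutions is the gradient flow of the bending energy in the metric given by its resistance, a point of view used for simpler fiber models in \cite{AO,Omodel}. The Stokes resistance is a minimum of the viscous dissipation, so we can estimate it with test fields and need no symbol calculus. There are three main steps. First, the metric is Lipschitz in the centerline in $H^2$, uniformly in $\epsilon$, with a loss of derivatives small enough for the bending term to absorb. Second, the dissipation rate satisfies an estimate of Riccati type, which gives existence for a time independent of $\epsilon$. Third, repeated comparison with resistive force theory shows that the dissipation rate keeps returning below a fixed level, so the local result can be iterated indefinitely.

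Section \ref{sec_wp} proves Theorem \ref{thm_wp} from two propositions on the resistance. These are established in Section \ref{sec_res} and Appendix \ref{app}, independently of the evolution. Section \ref{sec_err} proves Theorems \ref{thm_err} and \ref{thm_glob}.

\section{Well-posedness of the fiber evolution}\label{sec_wp}
We begin with a variational formulation. For $v,w\in H^2(\T;\R^3)$ let
\[ Q(v,w)=\int_\T\big(v_{ss}\cdot w_{ss}-4\pi^2v_s\cdot w_s\big)ds,\qquad Q(v)=Q(v,v)=(2\pi)^4\sum_nn^2(n^2-1)|\widehat v(n)|^2 . \]
Thus $Q\ge0$. On $\cC$ we use the energy $E(X)=\frac12Q(X)=\frac12\int\kappa^2ds-2\pi^2$. For every $\mu>0$,
\begin{equation}\label{interp}
(1-\mu)\|v\|_2^2\le Q(v)+C_\mu\|v\|^2,\qquad \|v\|_2\|v\|_{7/4}\le\mu Q(v)+C_\mu\|v\|^2 .
\end{equation}
Since $H^{7/4}\subset C^1$, it follows that
\begin{equation}\label{garding}
Q(v)+\int_\T\zeta|v_s|^2ds\ge\tfrac78\|v\|_2^2-C\|v\|^2,
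\end{equation}
where $C$ depends only on a bound for $\|\zeta\|$. The tangent space to $\cC$ at $X$ is $T_X=\{w\in H^2:X_s\cdot w_s=0\}$. We will use the following identity, familiar from the theory of sphere-valued maps:
\begin{equation}\label{sphere}
X_s\cdot Z_s=-Y_s\cdot Z_s=\tfrac12|Z_s|^2\qquad\text{for }X,Y\in\cC,\ Z=X-Y .
\end{equation}
Because of it, we never have to estimate the difference of two tensions.

\begin{definition}[Resistance law]
A resistance law on $\cK\subset\cC$ with constant $K\ge1$ is a family of inner products $a_X$ on $H^1(\T;\R^3)$, $X\in\cK$, whose norms $|v|_X=a_X(v,v)^{1/2}$ satisfy the following for all $X,Y\in\cK$.
\begin{enumerate}
\item[(R1)] $K^{-1}\|v\|\le|v|_X\le K\|v\|_1$ and $|v|_X\le K|v|_Y$ for $v\in H^1$.
\item[(R2)] $\big||v|_X-|v|_Y\big|\le K\|X-Y\|_2\|v\|_{7/4}$ for $v\in H^2$.
\item[(R3)] For $v\in H^2$, the functional $a_X(v,\cdot)$ is represented by an element of $L^2$.
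\end{enumerate}
The law is \emph{normalized} if $|v|_X\le4\|v\|_1$. The distance between two laws on $\cK$ is
\[ \dist(a,b)=\sup\big\{|a_X(v,v)-b_X(v,v)|:\ X\in\cK,\ \|v\|_2\le1\big\}. \]
\end{definition}

By symmetry, $|(a_X-b_X)(v,w)|\le\dist(a,b)\|v\|_2\|w\|_2$. Also, (R1) and (R2) give $|(a_X-a_Y)(v,v)|\le C_K\|X-Y\|_2|v|_X\|v\|_{7/4}$. Polarizing this with $|v|_X=|w|_X=1$ and rescaling, we obtain
\begin{equation}\label{polar}
|(a_X-a_Y)(v,w)|\le C_K\|X-Y\|_2\big(|v|_X\|w\|_{7/4}+\|v\|_{7/4}|w|_X\big).
\end{equation}

\begin{definition}[Weak solution]
Let $a$ be a resistance law on $\cK$. An \emph{$a$-solution} on $[0,T]$ is a map $X\in H^1(0,T;H^2)$ with values in $\cK$ such that $D(t)=a_X(X_t,X_t)$ is essentially bounded and, for almost every $t$,
\begin{equation}\label{weak}
a_X(X_t,w)+Q(X,w)=0\qquad\text{for all }w\in T_X .
\end{equation}
A time is \emph{regular} if $X$ is differentiable there as a map into $H^2$ and \eqref{weak} holds.
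\end{definition}

At a regular time $X_t\in T_X$. Hence
\begin{equation}\label{energy}
\frac d{dt}E(X)=-D,\qquad D^{1/2}=S_a(X):=\sup\{Q(X,w):w\in T_X,\ |w|_X\le1\}.
\end{equation}
We call $S_a(X)$ the slope at $X$. By (R1), $S_a(X)\le CK\|X_s\|_3$ if $X\in H^4$.

\subsection{Dependence of the resistance on $\epsilon$}
The three laws that concern us are given by
\begin{align*}
a^\RF_X(v,w)&=4\pi\ip vw-2\pi\ip{v\cdot\be}{w\cdot\be},\\
a^\SB_X(v,w)&=\lambda\ip{\cL^\SB[X]^{-1}v}{w},\\
a^\St_X(v,v)&=\lambda\min\Big\{\int_{\Omega_\epsilon}2|\cE(U)|^2dx:\ U\in D^{1,2}(\Omega_\epsilon),\ \dive U=0,\ U|_{\Gamma_\epsilon}=v(s)\Big\}.
\end{align*}
The first equals $\lambda\ip{\cL^\RF[X]^{-1}v}w$. It is a normalized law on all of $\cC$ with an absolute constant, as one checks directly. For the other two we have the following.

\begin{proposition}[Uniform bounds]\label{prop_law}
Let $\cK\subset\cK(B,c)$ with $c>0$. There is $\epsilon_1>0$, depending only on $c$ and on a bound for the curvature of the curves in $\cK$, such that for $\epsilon<\epsilon_1$ the forms $a^\St$ and $a^\SB$ are resistance laws on $\cK$ with a constant $K=K(B,c)$. In both cases every $v\in H^2$ can be written as $v=\lambda^{-1}\cL[X]f$ with $f\in L^2$, and for any such $f$ we have $a_X(v,\cdot)=\ip f\cdot$.
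\end{proposition}

\begin{proposition}[Consistency]\label{prop_cons}
Let $B,c>0$. For $\epsilon$ sufficiently small, depending on $B$ and $c$, the laws $a^\St$ and $a^\SB$ on $\cK(B,c)$ are normalized, and
\[ \dist(a^\St,a^\SB)\le C\epsilon\lambda^{1/2},\qquad\dist(a^\SB,a^\RF)\le C\lambda^{-1},\qquad C=C(B,c). \]
\end{proposition}

The normalization prevents a circular argument. It lets us bound the $H^3$ norm of the centerline by the dissipation with a constant that does not itself depend on $B$.

\subsection{The tension}
It is convenient to use the shifted tension $\zeta=\tau+4\pi^2$, which vanishes for a circle.

\begin{lemma}[Tension estimate]\label{lem_ten}
Let $X\in\cC$ with $E(X)\le E_0$, and suppose that $F\in H^{-1}$ satisfies $Q(X,w)=\ip Fw$ for all $w\in T_X$. Then $X\in H^3$, and there is a unique $\zeta\in L^2$ such that
\begin{equation}\label{EL}
Q(X,w)+\int_\T\zeta X_s\cdot w_s\,ds=\ip Fw\qquad\text{for all }w\in H^2 .
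\end{equation}
With a constant $C_0$ depending only on $E_0$,
\begin{equation}\label{ten}
\|X_s\|_2\le C_0(1+\|F\|_{-1}),\qquad\|\zeta\|\le C_0\big(\|F\|_{-1}+E(X)^{1/2}\big).
\end{equation}
If $F\in L^2$, then $X\in H^4$, $\zeta\in H^1$ and $\|\zeta\|_{L^\infty}\le C_0(1+\|F\|)$.
\end{lemma}

\begin{proof}
Let $A=\int_\T(\Id-\ee)ds$. For a unit vector $\xi$, the function $\xi\cdot\be$ has mean zero and so vanishes at some $s_0$. Then $|\xi\cdot\be(s)|^2\le|s-s_0|\|\kappa\|^2$, which gives $\xi\cdot A\xi\ge(2\|\kappa\|^2)^{-1}$. Thus $A^{-1}$ is bounded in terms of $E_0$.

For a scalar function $\varphi$ set $\xi_\varphi=A^{-1}\int\varphi\be\,ds$. If $\varphi\in H^1$, define $w_\varphi\in H^2$ of mean zero by
\begin{equation}\label{wphi}
\p_sw_\varphi=(\varphi+\be\cdot\xi_\varphi)\be-\xi_\varphi .
\end{equation}
The right side has mean zero, and $X_s\cdot\p_sw_\varphi=\varphi$. Constants belong to $T_X$, so $F=-G_s$ for some $G$ of mean zero with $\|G\|\lesssim\|F\|_{-1}$. Put $\gamma=G\cdot\be-\kappa^2+4\pi^2\in L^1$. Using $\be\cdot\be_s=0$ and $\int\be\,ds=0$, we compute
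\[ \ip F{w_\varphi}-Q(X,w_\varphi)=\int_\T\gamma\,(\varphi+\be\cdot\xi_\varphi)\,ds=\int_\T(\gamma+\be\cdot\xi_\gamma)\,\varphi\,ds . \]
For any $w\in H^2$ we have $w-w_\varphi\in T_X$ with $\varphi=X_s\cdot w_s$. Therefore \eqref{EL} holds if and only if $\zeta=\gamma+\be\cdot\xi_\gamma$. In the sense of distributions, \eqref{EL} says that
\begin{equation}\label{third}
X_{sss}=(\zeta-4\pi^2)\be-G-\int_\T\zeta\be\,ds .
\end{equation}
The right side has $L^1$ norm at most $C(1+\|G\|)$, so $X\in C^2$ and $\|\kappa\|_{L^\infty}\le C(1+\|G\|)$. Fenchel's inequality $\int\kappa\,ds\ge2\pi$ gives $\|\kappa-2\pi\|^2\le2E(X)$. Hence
\[ \|\kappa^2-4\pi^2\|\le C(1+\|G\|)E(X)^{1/2}. \]
This proves the bound for $\|\zeta\|$, and \eqref{third} gives the bound for $\|X_s\|_2$. If $F\in L^2$, then $\|G\|_1\lesssim\|F\|$, so $\zeta\in H^1$, and $X\in H^4$ by \eqref{third}. The last estimate follows from $\|\kappa\|_{L^\infty}^2\lesssim\|X_{ss}\|\|X_{ss}\|_1\le C(1+\|G\|)$.
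\end{proof}

For an $a$-solution $X$, we apply the lemma at regular times with $F=-a_X(X_t,\cdot)$ and denote the multiplier by $\zeta_X$. By (R3), $X(t)\in H^4$ at these times, and $-F$ is the force $f$ in \eqref{evol}. In view of Proposition \ref{prop_law}, weak and strong solutions with values in $\cK$ therefore coincide for each of our three laws. If $a$ is normalized, then
\begin{equation}\label{beta}
E(X)\le E_0,\quad D\le M^2\qquad\Longrightarrow\qquad\|X_s\|_2\le\beta(M):=C_0(1+4M).
\end{equation}

\subsection{Stability and local existence}
\begin{proposition}[Stability]\label{prop_stab}
Let $a$ and $b$ be laws on $\cK$ with constant $K$ and $\dist(a,b)\le\eta\le1$. Let $X$ be an $a$-solution and $Y$ a $b$-solution on $[0,T]$ with $X(0)=Y(0)$, both with energy at most $E_0$ and dissipation at most $M^2$. Set $m(t)=\|X_t\|_2+\|Y_t\|_2+\|\zeta_X\|+\|\zeta_Y\|$. Then
\[ \err_T(X-Y)\le C\eta\exp\Big(C\int_0^T(m+m^2)\,dt\Big), \]
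where $C$ depends only on $K$, $E_0$ and $M$. In particular, $a$-solutions are unique.
\end{proposition}

\begin{proof}
Let $Z=X-Y$ and $y=b_X(Z,Z)$. By \eqref{polar}, $y$ is absolutely continuous, and $\frac12y'=b_X(Z_t,Z)+r_b$ with $|r_b|\le C\|X_t\|_2\,y^{1/2}\|Z\|_2$. Test the equations \eqref{EL} for $X$ and for $Y$ with $Z$, subtract, and use \eqref{sphere}. This gives
\begin{equation}\label{diffid}
\tfrac12y'+Q(Z)=r_b-\tfrac12\int_\T(\zeta_X+\zeta_Y)|Z_s|^2ds-(a_X-b_X)(X_t,Z)-(b_X-b_Y)(Y_t,Z).
\end{equation}
By \eqref{polar}, the right side is at most
\[ Cm\,(y^{1/2}+\eta)\|Z\|_2+C\widetilde m\,\|Z\|_2\|Z\|_{7/4},\qquad\widetilde m=\|\zeta_X\|+\|\zeta_Y\|+b_Y(Y_t,Y_t)^{1/2}. \]
We have $\widetilde m\le C\min(1,m)$ by (R1) and \eqref{ten}. Since $\|Z\|^2\le K^2y$, the inequalities \eqref{interp} yield
\[ y'+Q(Z)\le C(m+m^2)(y+\eta^2). \]
By Gronwall's inequality, $\sup y+\int_0^TQ(Z)\,dt\le C\eta^2\exp(C\int_0^T(m+m^2)\,dt)$. Finally,
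\[ Q(Z(t))=2\int_0^tQ(Z,Z_t)\,dt'\le C\Big(\int_0^TQ(Z)\,dt'\Big)^{1/2}\Big(\int_0^Tm^2\,dt'\Big)^{1/2}. \]
Together with \eqref{interp}, these estimates control each term of $\err_T(Z)$.
\end{proof}

We construct solutions by minimizing movements \cite{AGS}, a method applied to inextensible curves with a local drag law by Oelz \cite{Oelz}.

\begin{proposition}[Local existence]\label{prop_loc}
Given $E_0,M,K$ and $c\ge0$, there is $T_0\in(0,1]$ with the following property. Let $B\ge\beta(2M)$, and let $a$ be a normalized law on $\cK(B,c)$ with constant $K$. If $X^0\in\cK(B,2c)$ has $E(X^0)\le E_0$ and $S:=S_a(X^0)\le M$, then there is an $a$-solution on $[0,T_0]$ with $X(0)=X^0$, and
\begin{equation}\label{locbd}
\operatorname*{ess\,sup}_{[0,T_0]}D\le4S^2,\qquad\int_0^{T_0}\|X_t\|_2^2\,dt\le4S^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the scheme.} Let $h=T_0/N$ with $N$ large. Put $X^{-1}=X^0$, $V^0=0$ and $D_0=S^2$. By the Hahn--Banach theorem, $Q(X^0,\cdot)$ extends from $T_{X^0}$ to a functional $F^0$ on $H^1$ with $|\ip{F^0}w|\le S|w|_{X^0}$. Given $X^n\in\cK(B,c)$, let $X^{n+1}$ minimize
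\[ E(X)+\frac1{2h}|X-X^n|_{X^n}^2 \]
over $\cC$. A minimizer exists because the functional is coercive and weakly lower semicontinuous on the weakly closed set $\cC\subset H^2$, and $E(X^{n+1})\le E(X^n)\le E_0$. Define
\[ V^{n+1}=\frac{X^{n+1}-X^n}h,\qquad D_{n+1}=|V^{n+1}|_{X^n}^2,\qquad F^{n+1}=-a_{X^n}(V^{n+1},\cdot). \]
By \eqref{wphi}, the constraint map $X\mapsto|X_s|^2$ from $H^2$ to $H^1$ has surjective derivative on $\cC$. The first variation therefore vanishes on $T_{X^{n+1}}$. Lemma \ref{lem_ten} now gives, at every index constructed so far, a function $\zeta^n$ with
\begin{equation}\label{disc}
Q(X^n,w)+\int_\T\zeta^nX^n_s\cdot w_s\,ds=\ip{F^n}w,\qquad|\ip{F^n}w|\le D_n^{1/2}|w|_{X^{n-1}} .
\end{equation}

We show by induction on $n\le N$ that $X^n\in\cK(B,c)$ and
\begin{equation}\label{Gn}
G_n:=D_n+h\sum_{j\le n}\|V^j\|_2^2+\frac h2\|V^n\|_2^2\le(1-C_1h)^{-n}S^2\le4S^2 .
\end{equation}
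The constant $C_1$, and each $C$ below, depends only on $E_0$, $M$ and $K$. We choose $T_0$ so that $\exp(2C_1T_0)\le4$ and, if $c>0$, so that $4MT_0^{1/2}\le c$. The last inequality in \eqref{Gn} then holds for small $h$. Assume the claim up to $n$, and write $V=V^{n+1}$.

\emph{Step 2: a rough bound.} By \eqref{ten}, $\|\zeta^n\|\le C$. Minimality, \eqref{disc}, \eqref{sphere} and \eqref{garding} give
\begin{align*}
\frac h2D_{n+1}\le E(X^n)-E(X^{n+1})&=-h\ip{F^n}V-\frac{h^2}2\Big(Q(V)+\int_\T\zeta^n|V_s|^2ds\Big)\\
&\le2hKMD_{n+1}^{1/2}+Ch^2D_{n+1}.
\end{align*}
For small $h$ we obtain $D_{n+1}^{1/2}\le8KM$, and hence $\|\zeta^{n+1}\|\le C$.

\emph{Step 3: the dissipation estimate.} Subtract the equations \eqref{disc} at $n+1$ and $n$, with $w=V$. By \eqref{sphere} and (R2),
\begin{align*}
D_{n+1}+h\Big(Q(V)+\frac12\int_\T(\zeta^{n+1}+\zeta^n)|V_s|^2ds\Big)&=-\ip{F^n}V\\
&\le D_n^{1/2}D_{n+1}^{1/2}+2MKh\|V^n\|_2\|V\|_{7/4}.
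\end{align*}
By interpolation, the last term is at most $h\big(\frac14\|V^n\|_2^2+\frac18\|V\|_2^2+CD_{n+1}\big)$. Using \eqref{garding} on the left, we find
\[ D_{n+1}+\tfrac32h\|V^{n+1}\|_2^2\le D_n+\tfrac12h\|V^n\|_2^2+C_1hD_{n+1}. \]
Thus $G_{n+1}\le G_n+C_1hG_{n+1}$, which proves \eqref{Gn} at $n+1$. Since the law is normalized, $\|F^{n+1}\|_{-1}\le8M$, and so $\|X^{n+1}_s\|_2\le\beta(2M)\le B$. Also $\|X^{n+1}-X^0\|_2\le2MT_0^{1/2}$, so $c_\Gamma(X^{n+1})\ge c$ by \eqref{chord}. This completes the induction.

\emph{Step 4: the limit.} The piecewise affine interpolants are bounded in $H^1(0,T_0;H^2)\cap L^\infty(0,T_0;H^3)$. Along a subsequence they converge to some $X$ in $C([0,T_0];H^2)$, and their time derivatives converge weakly in $L^2(0,T_0;H^2)$. The piecewise constant interpolants converge uniformly in $H^2$ to the same limit, so $X(t)\in\cK(B,c)$. The multipliers converge weakly-$*$ in $L^\infty(0,T_0;L^2)$ along a further subsequence. By \eqref{polar}, the forms $a_{X^n}$ converge to $a_{X(t)}$ as bilinear forms on $H^2$, uniformly in $t$. We may therefore pass to the limit in \eqref{disc}, integrated over any time interval, and obtain \eqref{weak}. The bounds \eqref{locbd} follow from \eqref{Gn} by weak lower semicontinuity on arbitrary time intervals.
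\end{proof}

\subsection{Continuation}
Iterating \eqref{locbd} alone would allow the slope to double at each step. To prevent this we compare with resistive force theory. For that law the stability estimate needs only the $L^2$ norm of the velocity, which the energy controls.

\begin{lemma}\label{lem_comp}
Let $a$ be a law on $\cK$ with $\dist(a,a^\RF)\le\eta$, let $X$ be an $a$-solution, and let $Y$ be an $a^\RF$-solution with values in $\cC$. Suppose that both have energy at most $E_0$. Then $Z=X-Y$ and $y=a^\RF_X(Z,Z)$ satisfy
\[ y'\le C\big(1+\|X_t\|^2+\|Y_t\|^2+\Theta\big)y+C\eta^2\|X_t\|_2^2,\qquad\Theta=\min\big(\|\zeta_X\|_{L^\infty}^2,\|\zeta_X\|^{8/3}\big), \]
where $C$ depends only on $E_0$.
\end{lemma}

\begin{proof}
We use \eqref{diffid} with $b=a^\RF$. An integration by parts gives
\[ r_b=-2\pi\int_\T(Z\cdot X_s)(Z\cdot X_{ts})\,ds=2\pi\int_\T X_t\cdot\p_s\big((Z\cdot X_s)Z\big)ds, \]
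and therefore
\[ |r_b|\le C\|X_t\|\big(\|Z\|\|Z_s\|_{L^\infty}+\|Z\|_{L^\infty}^2\|X_{ss}\|\big)\le C\|X_t\|\|Z\|\|Z\|_2 . \]
The last term of \eqref{diffid} is at most $C\|Z_s\|_{L^\infty}\|Y_t\|\|Z\|$, and the one before it is at most $\eta\|X_t\|_2\|Z\|_2$. For the tensions, interpolation and the embedding $H^{1/4}\subset L^4$ give
\[ \int_\T|\zeta||Z_s|^2ds\le C\min\big(\|\zeta\|_{L^\infty}\|Z\|\|Z\|_2,\ \|\zeta\|\|Z\|^{3/4}\|Z\|_2^{5/4}\big), \]
and $\|\zeta_Y\|_{L^\infty}\le C(1+\|Y_t\|)$ by Lemma \ref{lem_ten}. Young's inequality and \eqref{interp} complete the proof.
\end{proof}

The next lemma recovers global existence for resistive force theory \cite{AO}, with the smoothing estimate in the form that we need.

\begin{lemma}\label{lem_RF}
Every $Y^0\in\cC\cap H^4$ is the initial value of a unique global $a^\RF$-solution $Y$. Given $E_0$ and $M_0$, there is $M_1$ such that, if $E(Y^0)\le E_0$, then $D(t)\le M_1^2$ for almost every $t\ge\frac12$. If also $S_{a^\RF}(Y^0)\le M_0$, this holds for almost every $t\ge0$.
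\end{lemma}

\begin{proof}
Propositions \ref{prop_stab} and \ref{prop_loc}, with $c=0$, give a unique maximal solution. Apply Lemma \ref{lem_comp} with $X=Y(\cdot+h)$ and $\eta=0$. Here $\Theta\le C(1+\|X_t\|^2)$ by Lemma \ref{lem_ten}, and $\int D\,dt\le E_0$. Use Gronwall's inequality, divide by $h^2$ and let $h\to0$. We obtain
\[ D(t_2)\le C(E_0)D(t_1)\qquad\text{for regular times }t_1<t_2\le t_1+1 . \]
For $t_2\ge\frac12$, averaging over $t_1\in(t_2-\frac12,t_2)$ gives $D(t_2)\le2C(E_0)E_0$. For $t_2\le1$, taking $t_1$ near $0$ and using \eqref{locbd} gives $D(t_2)\le4C(E_0)S_{a^\RF}(Y^0)^2$. In particular the slope stays bounded, so the solution is global by Proposition \ref{prop_loc}.
\end{proof}

\begin{proposition}[Continuation]\label{prop_cont}
Let $E_0,M_0,c>0$, put $M=M_0+M_1+1$, and let $B\ge\beta(2M)$. For every $K$ there are $\eta_0,C>0$ with the following property. Let $a$ be a normalized law on $\cK(B,c)$ with constant $K$ and $\dist(a,a^\RF)\le\eta_0$. Let $X^0\in\cK(B,2c)\cap H^4$ have energy at most $E_0$, and slope at most $M_0$ for both $a$ and $a^\RF$. Then there is an $a$-solution with $X(0)=X^0$, defined either on $[0,\infty)$ or on an interval $[0,T]$ with $c_\Gamma(X(T))<2c$, such that
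\begin{equation}\label{contbd}
D\le4M^2\quad\text{almost everywhere},\qquad\sup_J\int_J\|X_t\|_2^2\,dt\le C .
\end{equation}
\end{proposition}

\begin{proof}
Let $T_0$ be given by Proposition \ref{prop_loc}. We construct times $0=t_0<t_1<\cdots$ with
\[ t_{j+1}\in I_j:=[t_j+T_0/2,\ t_j+T_0],\qquad S_a(X(t_j))\le M, \]
and stop if $c_\Gamma(X(t_j))<2c$. Suppose that we have reached $t_j$ without stopping. Proposition \ref{prop_loc} extends $X$ to $[0,t_j+T_0]$. The bounds \eqref{contbd} hold there with $C$ independent of $j$, because an interval of length $1$ meets at most $2+2/T_0$ of the pieces. It remains to find $t_{j+1}$.

If $t_j\le1$, let $t'=0$. Otherwise let $t'$ be a regular time in $[t_j-1,t_j-\frac12]$. In both cases $X(t')\in H^4$. Let $Y$ be the $a^\RF$-solution with $Y(t')=X(t')$. By Lemma \ref{lem_RF}, its dissipation is at most $M_1^2$ on $I_j$, so $\|Y_s\|_2\le B$ there by \eqref{beta}.

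We apply Lemma \ref{lem_comp} on $[t',t_j+T_0]$, which has length at most $2$. The functions $\|X_t\|$ and $\|\zeta_X\|$ are bounded by \eqref{contbd} and \eqref{ten}, and $\int\|Y_t\|^2dt\le E_0$. Hence $\|X-Y\|\le C\eta_0$ on this interval. This constant depends neither on $j$ nor on the $H^4$ norm of $X(t')$, which we do not control. Interpolating with the $H^3$ bounds, we get $\|X-Y\|_2\le C\eta_0^{1/3}$ on $I_j$, and so $|E(X)-E(Y)|\le C\eta_0^{1/3}$ there. The energy identities \eqref{energy} for $X$ and $Y$ now show that the dissipation of $X$ satisfies
\[ \int_{I_j}D\,dt\le M_1^2|I_j|+C\eta_0^{1/3}<M^2|I_j| \]
if $\eta_0$ is small. Thus $I_j$ contains a regular time $t_{j+1}$ with $S_a(X(t_{j+1}))=D(t_{j+1})^{1/2}\le M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_wp}]
The constants are chosen in the following order. The initial energy is at most some $E_0(R_0)$. Proposition \ref{prop_law} on $\cK(R_0,c)$ bounds the slope of $X^{\rm in}$, for all three laws, by some $M_0(R_0,c)$. This fixes $M$, and we take $B=\max(R_0,\beta(2M))$. Proposition \ref{prop_law} on $\cK(B,c/2)$ then fixes $K$, and Proposition \ref{prop_cont}, with $c/2$ in place of $c$, fixes $\eta_0$. By Proposition \ref{prop_cons}, the laws $a^\St$ and $a^\SB$ are normalized and within $\eta_0$ of $a^\RF$ once $\epsilon$ is small. Proposition \ref{prop_cont} gives the solution and the bound \eqref{unif}. We stop the solution when $c_\Gamma$ first equals $c$.

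For uniqueness, let $\widetilde X$ be another strong solution that agrees with $X$ up to a time $t_0$. By interpolation it is continuous with values in $C^2$. For a short time after $t_0$, both solutions thus have $c_\Gamma\ge c/2$ and $\kappa\le2B+1$, and take values in some $\cK(B',c/2)$. The threshold $\epsilon_1$ in Proposition \ref{prop_law} does not depend on $B'$, so we may assume $\epsilon_0\le\epsilon_1$. Proposition \ref{prop_stab} with $\eta=0$ shows that the solutions agree beyond $t_0$, and hence everywhere.
\end{proof}

\section{Slender body residual calculations}\label{sec_res}
In this section we prove Proposition \ref{prop_law} for $a^\SB$, and then Proposition \ref{prop_cons}. The curves $X$ and $Y$ belong to $\cK(B,c)$ with $c>0$, we write $d=\|X-Y\|_2$ and $\ell=\delta\epsilon$, and implied constants depend on $B$ and $c$. The norms of $a_X^\St$ and $a_X^\SB$ are denoted by $|\cdot|_\St$ and $|\cdot|_\SB$.

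\subsection{The regularized operator: setup}
We compare the kernel in \eqref{LSB} with the convolution kernel
\[ k(r)=(\pi^{-2}\sin^2\pi r+\ell^2)^{-1/2}=(r^2+\ell^2)^{-1/2}+O(|r|),\qquad|r|\le\tfrac12 . \]
The function $(|x|^2+\ell^2)^{-1/2}$ on $\R^2$ is a positive superposition of Gaussians, so it is positive definite. Restricting it to a circle of length $1$ shows that $\widehat k(n)\ge0$. Since $0<k(r)\lesssim1/|r|$, we also have
\begin{equation}\label{khat}
\widehat k(n)\le\widehat k(0)=2\lambda+O(1),\qquad|\widehat k(n)-\widehat k(n')|\lesssim\log(2+|n-n'|).
\end{equation}
Let $\omega=1+\widehat k$ and $\|f\|_\omega^2=\sum\omega(n)|\widehat f(n)|^2$, and let $\|\cdot\|_{1/\omega}$ be the dual norm. By \eqref{khat}, $\omega(n)\lesssim\omega(n')\log(2+|n-n'|)$. Taking $n=0$ gives
\begin{equation}\label{omega}
\|f\|+\lambda^{1/2}\|f\|_{-1/8}\lesssim\|f\|_\omega\lesssim\lambda^{1/2}\|f\| .
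\end{equation}
The same inequality, applied to each Fourier mode of a multiplier $g$, gives
\begin{equation}\label{mult}
\|gf\|_\omega\lesssim\sum_n|\widehat g(n)|\log^{1/2}(2+|n|)\,\|f\|_\omega\lesssim\|g\|_1\|f\|_\omega .
\end{equation}

Let $P(\xi)=\Id+(\sqrt2-1)\xi\xi^{\rm T}$ and $P_X=P(\be)$, so that $P_X^2=\Id+\ee$. Let $\Lambda_X$ be the matrix in square brackets in \eqref{LSB}. Its eigenvalues are $1+2\log\delta$ and $4\log\delta-2$, and both are positive. We define $\cR_X$ by
\begin{equation}\label{decomp}
8\pi\cL^\SB[X]f=\Lambda_Xf+P_X\big(k*(P_Xf)\big)+\cR_Xf .
\end{equation}

\begin{lemma}\label{lem_rem}
We have $\|\cR_Xf\|_{1/8}\lesssim\|f\|$ and $\|(\cR_X-\cR_Y)f\|\lesssim d\|f\|$.
\end{lemma}

\begin{proof}
For $s'=s+r$ with $0<|r|\le\frac12$, put $q=(X(s')-X(s))/r$, so that $c\le|q|\le1$. The kernel of $\cR_X$ is $\Psi_r(z_X)$, where $z_X=(q,\be(s),\be(s'))$ and
\[ \Psi_r(q,\xi,\xi')=\frac{\Id+qq^{\rm T}/|q|^2}{(r^2|q|^2+\ell^2)^{1/2}}-P(\xi)P(\xi')k(r). \]
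After multiplication by a fixed cutoff equal to $1$ on $\{c\le|q|\le1,\ |\xi|=|\xi'|=1\}$, the first and second derivatives of $\Psi_r$ are $O(1/|r|)$ on $\R^9$. At $z_X^0=(\be(s),\be(s),\be(s))$ we have
\[ \Psi_r(z^0_X)=(\Id+\ee)\big((r^2+\ell^2)^{-1/2}-k(r)\big). \]
This is $O(1)$, and it changes by $O(d)$ when $X$ is replaced by $Y$. Since $q$ is the average of $\be$ over $[s,s']$ and $H^1\subset C^{1/2}$,
\[ |z_X-z_X^0|\lesssim|r|,\qquad|z_X^0-z_Y^0|\lesssim d,\qquad|(z_X-z_X^0)-(z_Y-z_Y^0)|\lesssim d|r|^{1/2}. \]
The mean value theorem, applied to $\Psi_r(z)-\Psi_r(z^0)$, now gives
\[ |\Psi_r(z_X)|\lesssim1,\qquad|\Psi_r(z_X)-\Psi_r(z_Y)|\lesssim d|r|^{-1/2}. \]
The second assertion follows from Schur's test.

Off the diagonal, the derivative of the kernel in $s$ at fixed $s'$ is $O(r^{-2})$. Its increment over a step $h$ is thus $O(\min(1,|h|/r^2))$, which has norm $O(|h|^{1/4})$ in $L^2(\T^2)$. Hence $\|\cR_Xf(\cdot+h)-\cR_Xf\|\lesssim|h|^{1/4}\|f\|$, and this implies the $H^{1/8}$ bound.
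\end{proof}

\begin{lemma}\label{lem_coer}
For small $\epsilon$, the symmetric operator $\cL^\SB[X]$ satisfies
\begin{equation}\label{coer}
\ip{\cL^\SB[X]f}f\simeq\|f\|_\omega^2,\qquad\|(\cL^\SB[X]-\cL^\SB[Y])f\|_{1/\omega}\lesssim d\|f\|_\omega .
\end{equation}
Proposition \ref{prop_law} holds for $a^\SB$, and
\begin{equation}\label{SBnorm}
\|v\|\lesssim|v|_\SB\lesssim\min\big(\|v\|_{1/8},\ \lambda^{1/2}\|v\|\big).
\end{equation}
\end{lemma}

\begin{proof}
The quadratic form of the first two terms in \eqref{decomp} is comparable to $\|P_Xf\|_\omega^2$. By \eqref{mult}, applied to $P_X$ and $P_X^{-1}$, this is comparable to $\|f\|_\omega^2$. By Lemma \ref{lem_rem} and \eqref{omega},
\[ |\ip{\cR_Xf}f|\lesssim\|f\|\|f\|_{-1/8}\lesssim\lambda^{-1/2}\|f\|_\omega^2 . \]
This proves the first part of \eqref{coer}. The smallness required of $\epsilon$ involves only $c$ and the curvature bound. The second part follows from \eqref{mult}, Lemma \ref{lem_rem} and $\|P_X-P_Y\|_1+\|\Lambda_X-\Lambda_Y\|_1\lesssim d$.

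It follows that $\cL^\SB[X]$ is invertible on $L^2$, with $\|\cL^\SB[X]^{-1}v\|_\omega\simeq\|v\|_{1/\omega}$ and $|v|_\SB^2\simeq\lambda\|v\|_{1/\omega}^2$. The dual form of \eqref{omega} gives \eqref{SBnorm}, and (R1) follows. The identity
\[ \cL^\SB[X]^{-1}-\cL^\SB[Y]^{-1}=\cL^\SB[X]^{-1}\big(\cL^\SB[Y]-\cL^\SB[X]\big)\cL^\SB[Y]^{-1} \]
gives $|(a^\SB_X-a^\SB_Y)(v,v)|\lesssim d|v|_\SB^2$, which implies (R2). Invertibility gives (R3) and the last statement of Proposition \ref{prop_law}.
\end{proof}

\begin{lemma}\label{lem_reg}
We have $\|\cL^\SB[X]g\|_j\lesssim\lambda\|g\|_j$ for $j=0,1$. If $v\in H^2$ and $\cL^\SB[X]f=\lambda v$, then
\begin{equation}\label{freg}
\|f\|_{7/8}\lesssim\|v\|_2,\qquad\|f\|_1\lesssim\lambda^{1/2}\|v\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let a subscript $h$ denote translation by $h$ in $s$. Then $(\cL^\SB[X]g)_h=\cL^\SB[X_h]g_h$ and $\|X_h-X\|_2\le B|h|$. By \eqref{coer} and \eqref{omega}, the $L^2$ operator norms of $\cL^\SB[X]$ and of $\cL^\SB[X_h]-\cL^\SB[X]$ are $O(\lambda)$ and $O(\lambda|h|)$. Taking difference quotients proves the first assertion. Next,
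\[ \cL^\SB[X](f_h-f)=\lambda(v_h-v)-\big(\cL^\SB[X_h]-\cL^\SB[X]\big)f_h, \]
so \eqref{coer} gives $\|f_h-f\|_\omega\lesssim\lambda\|v_h-v\|_{1/\omega}+|h|\|f\|_\omega$. Therefore
\[ \|f\|_\omega+\|f_s\|_\omega\lesssim\lambda\big(\|v\|_{1/\omega}+\|v_s\|_{1/\omega}\big)\lesssim\lambda^{1/2}\|v\|_2, \]
and \eqref{freg} follows from \eqref{omega}.
\end{proof}

\subsection{Velocity residual}
Fix $X$ and put $\mathcal T=\cL^\SB[X]-\cL^\St[X]$. For $f\in C^1(\T)$, let $u$ solve \eqref{PDE}, and let
\[ u^\SB(x)=\frac1{8\pi}\int_\T\mathcal G(x-X(s'))f(s')\,ds',\qquad\mathcal G(x)=\frac\Id{|x|}+\frac{xx^{\rm T}}{|x|^3}+\frac{\epsilon^2}2\Big(\frac\Id{|x|^3}-\frac{3xx^{\rm T}}{|x|^5}\Big), \]
be the slender body approximation of the flow. The static result of Mori, Ohm and Spirn \cite[Theorem 1.3, Propositions 3.7 and 3.10]{MOS} states that, for small $\epsilon$,
\begin{equation}\label{static}
\|\nabla(u^\SB-u)\|_{L^2(\Omega_\epsilon)}+\sup_{\Gamma_\epsilon}\big(|u^\SB-\cL^\KR[X]f|+|\p_\theta u^\SB|\big)\lesssim\epsilon\lambda\|f\|_{C^1},
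\end{equation}
with a constant depending only on $c_\Gamma$ and the maximal curvature. We convert this to an estimate in the norm $|\cdot|_\St$, which is defined on the range of $\cL^\St[X]$ as well as on $H^1$; see Appendix \ref{app}.

\begin{lemma}\label{lem_vel}
We have $\|\mathcal Tf\|\lesssim|\mathcal Tf|_\St\lesssim\epsilon\lambda^{3/2}\|f\|_{C^1}$ and $|\ip{\mathcal Tf}f|\lesssim\epsilon\lambda^{3/2}\|f\|_{7/8}^2$.
\end{lemma}

\begin{proof}
We first remove the regularization. The function $\phi(x)=x^{-1}-(x^2+\ell^2)^{-1/2}$ satisfies $\phi(x)+x|\phi'(x)|\lesssim x^{-1}\min(1,\ell^2/x^2)$ for $x>0$. Since $\int_{-1/2}^{1/2}(r^2+\ell^2)^{-1/2}dr=-2\log\ell+O(\ell^2)$, the difference $8\pi(\cL^\KR-\cL^\SB)f(s)$ equals
\[ \int_{-1/2}^{1/2}\Big(\phi(|R|)(\Id+\widehat R\widehat R^{\rm T})f(s+r)-\phi(|r|)(\Id+\ee)f(s)\Big)dr+O(\ell^2|f(s)|). \]
As $|R|\ge c|r|$ and $|R+r\be|\lesssim r^2$, the integrand is $O(\min(1,\ell^2/r^2)\|f\|_{C^1})$. Thus $|(\cL^\KR-\cL^\SB)f|\lesssim\epsilon\|f\|_{C^1}$.

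Let $g(s,\theta)=\cL^\SB[X]f(s)-u^\SB(X(s)+\epsilon\be_\rho)$. By \eqref{static}, $|g|+|\p_\theta g|\lesssim\epsilon\lambda\|f\|_{C^1}$. To bound $\p_sg$, integrate by parts in $s'$ to get, at $x=X(s)+\epsilon\be_\rho$,
\[ 8\pi\,\be(s)\cdot\nabla u^\SB(x)=\int_\T\Big((\be(s)-\be(s'))\cdot\nabla\mathcal G(x-X(s'))f(s')+\mathcal G(x-X(s'))f_s(s')\Big)ds' . \]
We have $|x-X(s')|\gtrsim\epsilon+|s-s'|$ by \cite[Lemma 3.1]{MOS}, so the integral is $O(\lambda\|f\|_{C^1})$. On $\Gamma_\epsilon$ the derivative $\p_s$ is a combination of $\be\cdot\nabla$ and $\p_\theta$ with bounded coefficients. With Lemma \ref{lem_reg}, this gives $\|\p_sg\|_{L^2(ds\,d\theta)}\lesssim\lambda\|f\|_{C^1}$.

Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $H=\chi(\rho/\epsilon)g(s,\theta)$. By \eqref{coords},
\[ \|\nabla H\|_{L^2(\Omega_\epsilon)}^2\lesssim\iint\big(|g|^2+|\p_\theta g|^2+\epsilon^2|\p_sg|^2\big)d\theta\,ds\lesssim\epsilon^2\lambda^2\|f\|_{C^1}^2 . \]
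The field $u^\SB-u+H$ has trace $\mathcal Tf(s)$. The first assertion now follows from \eqref{static}, \eqref{test} and \eqref{lower}.

In particular, $\mathcal T$ maps $H^{7/4}$ to $L^2$ with norm $O(\epsilon\lambda^{3/2})$. It is symmetric, so it maps $L^2$ to $H^{-7/4}$ with the same norm. By interpolation it maps $H^{7/8}$ to $H^{-7/8}$ with norm $O(\epsilon\lambda^{3/2})$.
\end{proof}

\subsection{Force residual}
The force associated with a velocity in $H^2$ is controlled by \eqref{freg} in $H^1$ but not in $C^1$. We therefore truncate it. The truncation error enters the dissipation quadratically, and for this reason it does not affect the rate.

\begin{proof}[Proof of Proposition \ref{prop_cons}]
Let $\|v\|_2=1$ and $\cL^\SB f=\lambda v$, omitting $X$ from the notation. For either law and any $g\in L^2$ we have $a(\lambda^{-1}\cL g,\cdot)=\ip g\cdot$; see \eqref{dual} for the Stokes case. Expanding the square gives
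\[ a(v,v)=2\ip gv-\lambda^{-1}\ip{\cL g}g+|v-\lambda^{-1}\cL g|^2 . \]
Subtracting the two identities, and setting $z=\lambda^{-1}\cL^\SB(f-g)$, we obtain
\begin{equation}\label{square}
a^\St(v,v)-a^\SB(v,v)=\lambda^{-1}\ip{\mathcal Tg}g+|z+\lambda^{-1}\mathcal Tg|_\St^2-|z|_\SB^2 .
\end{equation}
Let $g$ be the projection of $f$ onto the Fourier modes $|n|\le\epsilon^{-2/3}$. Lemma \ref{lem_reg} gives
\[ \|g\|_{7/8}\lesssim1,\qquad\|g\|_{C^1}\lesssim\epsilon^{-1/3}\lambda^{1/2},\qquad\|z\|\lesssim\epsilon^{2/3}\lambda^{1/2},\qquad\|z\|_1\lesssim\lambda^{1/2}. \]
By Lemma \ref{lem_vel}, the first term in \eqref{square} is $O(\epsilon\lambda^{1/2})$ and $\lambda^{-1}|\mathcal Tg|_\St\lesssim\epsilon^{2/3}\lambda$. By \eqref{upper} and \eqref{SBnorm}, also $|z|_\St+|z|_\SB\lesssim\epsilon^{2/3}\lambda$. Hence
\[ \dist(a^\St,a^\SB)\lesssim\epsilon\lambda^{1/2}+\epsilon^{4/3}\lambda^2\lesssim\epsilon\lambda^{1/2}. \]

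Next, since $8\pi\cL^\RF=2\lambda P_X^2$, it follows from \eqref{khat}, \eqref{decomp} and Lemma \ref{lem_rem} that $\|(\cL^\SB-\cL^\RF)g\|\lesssim\|g\|_1$ for all $g\in H^1$. Let $f^\RF=4\pi P_X^{-2}v$, so that $\cL^\RF f^\RF=\lambda v$. Then
\[ |a^\SB(v,v)-a^\RF(v,v)|=\lambda^{-1}\big|\ip{(\cL^\RF-\cL^\SB)f^\RF}f\big|\lesssim\lambda^{-1}\|f^\RF\|_1\|f\|\lesssim\lambda^{-1}. \]

It remains to prove the normalization. Let $|\cdot|$ be either $|\cdot|_\St$ or $|\cdot|_\SB$. Split $v\in H^1$ into the part $v_<$ with frequencies $|n|\le\lambda^{1/4}$ and the remainder $v_>$. The estimates just proved give
\[ |v_<|^2\le4\pi\|v\|^2+C\lambda^{-1}\|v_<\|_2^2\le(4\pi+C\lambda^{-1/2})\|v\|_1^2 . \]
By \eqref{upper} and \eqref{SBnorm}, $|v_>|\lesssim\|v_>\|_{1/2}+\lambda^{-1/2}\|v\|_1\lesssim\lambda^{-1/8}\|v\|_1$. Since $4\pi<16$, we have $|v|\le4\|v\|_1$ for small $\epsilon$.
\end{proof}

\section{Error estimates}\label{sec_err}
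\subsection{Estimating the error on a finite interval}
\begin{proof}[Proof of Theorem \ref{thm_err}]
Choose $c>0$ with $c_\Gamma(X^\RF)\ge4c$ on $[0,T]$. Choose $E_0$, $M_0$, $M$ and $B$ as in the proof of Theorem \ref{thm_wp}. For small $\epsilon$, Proposition \ref{prop_cont} applies on $\cK(B,c)$ to all three laws. It gives $X^\RF$ on $[0,T]$, and it gives $X^\St$ and $X^\SB$ either for all time or until their chord-arc constants have fallen below $2c$.

On any common interval of existence within $[0,T]$, the integral $\int(m+m^2)\,dt$ in Proposition \ref{prop_stab} is bounded independently of $\epsilon$, by \eqref{contbd} and \eqref{ten}. By Proposition \ref{prop_cons}, each of $X^\St$ and $X^\SB$ therefore stays within $C\lambda^{-1/2}$ of $X^\RF$ in $H^2$. By \eqref{chord}, its chord-arc constant stays above $3c$ when $\epsilon$ is small. Both solutions thus exist on $[0,T]$.

Proposition \ref{prop_stab} with $\eta=C\epsilon\lambda^{1/2}$ gives \eqref{errSB}, and with $\eta=C\lambda^{-1}$ it gives \eqref{errRF}. Convergence in $C^2$ follows by interpolation with the uniform $H^3$ bound.
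\end{proof}

\subsection{Estimating the error for all time}
We use two results of Miura \cite[Theorem 1.1 and Section 4]{Miura}; see also \cite{MR,MMR}, and \cite{LS} for the underlying classification of closed elasticae.
\begin{enumerate}
\item[(a)] Every $X\in\cC$ with $\int\kappa^2ds<C_8$ is embedded.
\item[(b)] Every closed elastica of length $1$ with $\int\kappa^2ds<C_8$ is a once-covered circle.
\end{enumerate}
Put $E_8=\frac12C_8-2\pi^2$. These facts give an inequality of \L ojasiewicz type on every sublevel set below $E_8$.

\begin{lemma}\label{lem_grad}
Let $0<E_1<E_8$. There are $c_1,C>0$ such that every $X\in\cC$ with $E(X)\le E_1$ satisfies $c_\Gamma(X)\ge c_1$. If in addition $X$ and $F$ are as in Lemma \ref{lem_ten}, then $E(X)\le C\|F\|_{-1}^2$.
\end{lemma}

\begin{proof}
Up to translations, the sublevel set is compact in $C^1$. The function $c_\Gamma$ is continuous on it by \eqref{chord} and positive by (a). This gives $c_1$.

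If the second assertion fails, there are $X^j,F^j,\zeta^j$ satisfying \eqref{EL} with $0<E^j:=E(X^j)\le E_1$ and $\|F^j\|_{-1}^2/E^j\to0$. By \eqref{ten}, after translating and passing to a subsequence, $X^j\to X$ in $H^2$ and $\zeta^j\rightharpoonup\zeta$ in $L^2$. The limit satisfies \eqref{EL} with $F=0$, so $X_{sss}-\tau X_s$ is a constant vector $\xi$, where $\tau=\zeta-4\pi^2$. Taking the scalar product with $X_s$ gives $\tau=-\kappa^2-\xi\cdot X_s$, and so $X$ is smooth. Taking the scalar product with $X_{ss}$ then shows that $\tau+\frac32\kappa^2$ is constant. Thus $X$ solves the elastica equation, and it is a circle by (b). It follows that $E^j\to0$, and $\|\zeta^j\|\to0$ by \eqref{ten}.

The part of $X^j$ with frequencies $|n|\ge2$ has $H^2$ norm $O(\sqrt{E^j})$. Write the derivative of the remaining part as $\xi_1\cos2\pi s+\xi_2\sin2\pi s$. Its length is $1+O(\sqrt{E^j})$ for every $s$. Taking $s=0,\frac14,\frac18$ shows that $(\xi_1,\xi_2)$ is within $O(\sqrt{E^j})$ of an orthonormal pair. Hence there is a once-covered circle $Y^j\in\cC$ such that $Z^j=X^j-Y^j$ satisfies $\|Z^j\|_2^2\le CE^j$. Since $Q(Y^j,\cdot)=0$, equations \eqref{EL} and \eqref{sphere} give
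\[ 2E^j=Q(X^j,Z^j)=\ip{F^j}{Z^j}-\frac12\int_\T\zeta^j|Z^j_s|^2ds\le C\|F^j\|_{-1}\sqrt{E^j}+C\|\zeta^j\|E^j=o(E^j). \]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_glob}]
If $E(X^{\rm in})<E_8$, then $X^{\rm in}$ is embedded by (a), and the general hypothesis holds with $T_1=0$. Choose $E_1$ with $E(X^\RF(T_1))<E_1<E_8$. Run the proof of Theorem \ref{thm_err} on $[0,T_1]$, with $c\le c_1/4$. For small $\epsilon$, all three solutions have $c_\Gamma\ge3c$ on $[0,T_1]$ and energy at most $E_1$ at time $T_1$. Their energies decrease, so $c_\Gamma\ge c_1$ at all later times. By Proposition \ref{prop_cont}, they are global and satisfy \eqref{contbd}.

Let $X$ be any one of them. Its law is normalized, so Lemma \ref{lem_grad} gives $E\le CD=-C\,dE/dt$ for $t\ge T_1$. Thus $E(X(t))\le C\exp(-2\nu t)$, with $C$ and $\nu>0$ independent of $\epsilon$. Let $T_0$ be as in Proposition \ref{prop_loc}. By \eqref{energy}, each interval $[t-T_0/2,t]\subset[0,\infty)$ contains a regular time $t'$ with $D(t')\le C\exp(-2\nu t)$. For large $t$ this is at most $M^2$, and we may apply Proposition \ref{prop_loc} from $t'$. By uniqueness, the resulting solution is $X$. Using \eqref{locbd} and \eqref{ten} for large $t$, and \eqref{contbd} for bounded $t$, we conclude that for almost every $t\ge0$,
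\[ D(t)+\|\zeta_X(t)\|^2+\int_t^{t+T_0/2}\|X_t\|_2^2\,dt'\le C\exp(-2\nu t). \]

It follows that $\int_t^\infty\|X_t\|_2\,dt'\le C\exp(-\nu t)$. Hence $X(t)$ converges in $H^2$, at this rate, to some $X^\infty\in\cC$ with $E(X^\infty)=0$. Such a curve has unit speed and only the frequencies $|n|\le1$, so it is a once-covered circle. Finally, $\int_0^\infty(m+m^2)\,dt$ is bounded independently of $\epsilon$ for each pair of solutions. The constant in Proposition \ref{prop_stab} does not depend on $T$, so \eqref{errSB} and \eqref{errRF} hold with $T=\infty$.
\end{proof}

\appendix
\section{Appendix: estimates for the Stokes resistance}\label{app}
Here we prove Proposition \ref{prop_law} for $a^\St$. All restrictions on $\epsilon$ in this appendix depend only on $c$ and the curvature bound. Norms of fields are taken over the fluid domain.

We use the following results of \cite[Lemmas 2.4--2.7]{MOS}, whose constants depend only on $c_\Gamma$ and the maximal curvature. Every $U\in D^{1,2}(\Omega_\epsilon)$ satisfies the Sobolev and Korn inequalities
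\begin{equation}\label{korn}
\|U\|_{L^6}\lesssim\|\nabla U\|_{L^2}\lesssim\|\cE(U)\|_{L^2}.
\end{equation}
If $U|_{\Gamma_\epsilon}=v(s)$, then $\|v\|\lesssim\lambda^{1/2}\|\nabla U\|_{L^2}$. Every $q\in L^2(\Omega_\epsilon)$ is the divergence of some $W\in D^{1,2}(\Omega_\epsilon)$ with zero trace and $\|\nabla W\|_{L^2}\lesssim\|q\|_{L^2}$.

\subsection{Upper and lower bounds}
Let $\mathcal V$ be the space of functions $v(s)$ that are traces of fields $U\in D^{1,2}(\Omega_\epsilon)$. The divergence of such a field can be removed without changing its trace. Hence the minimum defining $a^\St_X(v,v)$ is attained for every $v\in\mathcal V$, at a unique field $U_v$ that depends linearly on $v$. For \emph{any} $U\in D^{1,2}(\Omega_\epsilon)$ with trace $v$, this correction gives
\begin{equation}\label{test}
|v|_X\le\lambda^{1/2}\big(\sqrt2\,\|\cE(U)\|_{L^2}+C\|\dive U\|_{L^2}\big)\lesssim\lambda^{1/2}\|\nabla U\|_{L^2}.
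\end{equation}
The trace and Korn inequalities give
\begin{equation}\label{lower}
\|v\|\lesssim\lambda^{1/2}\|\nabla U_v\|_{L^2}\lesssim|v|_X .
\end{equation}
The weak solution $u$ of \eqref{PDE} is characterized by $\int2\cE(u):\cE(W)\,dx=\ip fw$ for all divergence-free $W$ with trace $w\in\mathcal V$ \cite[Definition 2.1]{MOS}. It is therefore the minimizer for its own trace, and for $v\in\mathcal V$ and $f\in L^2$,
\begin{equation}\label{dual}
\lambda v=\cL^\St[X]f\qquad\Longleftrightarrow\qquad a^\St_X(v,w)=\ip fw\quad\text{for all }w\in\mathcal V .
\end{equation}
In particular, $\cL^\St[X]$ is bounded and symmetric on $L^2$.

For $v\in H^1$, take $U=\psi(\rho)v(s)$ with $\psi(\epsilon)=1$. By \eqref{coords},
\[ \|\nabla U\|_{L^2}^2\lesssim\|v\|^2\int_\epsilon^{r_{\max}}|\psi'|^2\rho\,d\rho+\|v_s\|^2\int_\epsilon^{r_{\max}}\psi^2\rho\,d\rho . \]
For $\psi=\log_+(r_{\max}/\rho)/\log(r_{\max}/\epsilon)$ the two integrals are $O(\lambda^{-1})$ and $O(\lambda^{-2})$. For $\psi=\chi(\rho/\epsilon)$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, they are $O(1)$ and $O(\epsilon^2)$. Thus $H^1\subset\mathcal V$, and \eqref{test} gives
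\begin{equation}\label{upper}
|v|_X\lesssim\|v\|+\lambda^{-1/2}\|v\|_1,\qquad|v|_X\lesssim\lambda^{1/2}\big(\|v\|+\epsilon\|v\|_1\big).
\end{equation}

Now let $X,Y\in\cK$, and let $U_v$ be the minimizer for $X$. Multiply $U_v$ by $\chi(4\rho/r_{\max})$. By \eqref{korn}, this increases $\|\nabla U_v\|_{L^2}$ by at most a constant factor. The same function of $(\rho,\theta,s)$ defines a field around $Y$ with trace $v$, and its gradient has comparable norm by \eqref{coords}. Therefore $|v|_Y\lesssim|v|_X$. This completes the proof of (R1).

\subsection{Dependence on the centerline}
We prove (R2). Let $Z=Y-X$ and $d=\|Z\|_2$. By (R1) we may assume that $d$ is small in terms of $c$. We transport one fiber onto the other by a map whose gradient is within $O(d)$ of the identity. This map does not preserve cross sections, so we then correct the boundary values.

For $0\le\mu\le1$, the curves $X^\mu=X+\mu Z$ have speed in $[\frac12,1]$, chord-arc constant at least $c/2$, and the same bounds on $\|X^\mu_{ss}\|_{L^\infty}$ and $\|X^\mu_s\|_2$ as the curves in $\cK$. They have tubular neighborhoods of a common radius $r_1$, depending only on $c$ and the curvature bound, and we assume $8\epsilon<r_1$. For $x$ in such a neighborhood, let $s^\mu(x)$ be the parameter of the nearest point of $X^\mu$, and put $n^\mu=x-X^\mu(s^\mu)$ and $\rho^\mu=|n^\mu|$. We take $r_1$ so small that $|X^\mu_s|^2-n^\mu\cdot X^\mu_{ss}\ge\frac18$. By the implicit function theorem, $s^\mu(x)$ is $C^1$ in $(\mu,x)$, with bounded gradient in $x$.

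Let $\Phi^\mu$ be the flow, in the variable $\mu$, of the vector field
\[ \chi(4\rho^\mu(x)/r_1)\,Z(s^\mu(x)), \]
with $\Phi^0$ the identity. The field is $C^1$ in $x$ with gradient $O(d)$. Thus $\Phi^\mu$ is a $C^1$ diffeomorphism of $\R^3$, and $|\nabla\Phi^\mu-\Id|\lesssim d$. Along a trajectory with $\rho^\mu<r_1/4$, write $\sigma=s^\mu(\Phi^\mu x)$ and $n=n^\mu(\Phi^\mu x)$, and denote $d/d\mu$ by a dot. Then $\dot n=-\dot\sigma X^\mu_s(\sigma)$, which is orthogonal to $n$. The flow therefore preserves the distance to the centerline in this region, and $\Phi^1$ maps the fluid domain of $X$ onto that of $Y$. Differentiating $n\cdot X^\mu_s(\sigma)=0$ gives
\begin{equation}\label{slip}
\dot\sigma=g^\mu(\Phi^\mu x),\qquad g^\mu=\frac{n^\mu\cdot Z_s}{|X^\mu_s|^2-n^\mu\cdot X^\mu_{ss}},
\end{equation}
where functions of $s$ are evaluated at $s^\mu$. On the shell $\mathcal S^\mu=\{\epsilon<\rho^\mu<2\epsilon\}$ we have $|\nabla g^\mu|\lesssim d+\epsilon|Z_{ss}|+\epsilon^2d|X^\mu_{sss}|$. The cross sections of the shell have area $O(\epsilon^2)$, so
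\begin{equation}\label{gbd}
\|g^\mu\|_{L^\infty(\mathcal S^\mu)}+\|\nabla g^\mu\|_{L^2(\mathcal S^\mu)}\lesssim\epsilon d .
\end{equation}

Let $v\in H^2$, and extend $v_s$ to $\rho\ge\epsilon$ by
\[ \widetilde v(s,\rho)=\sum_{j\in\Z}\exp\big(2\pi ijs-|j|(\rho-\epsilon)\big)\,\widehat{v_s}(j). \]
Then $|\widetilde v|\lesssim\|v\|_{7/4}$ and $\iint(|\p_s\widetilde v|^2+|\p_\rho\widetilde v|^2)\,ds\,d\rho\lesssim\|v\|_{3/2}^2$. By \eqref{gbd}, the field
\[ G^\mu=\chi(\rho^\mu/\epsilon)\,\widetilde v(s^\mu,\rho^\mu)\,g^\mu \]
satisfies $\|\nabla G^\mu\|_{L^2(\mathcal S^\mu)}\lesssim\epsilon d\|v\|_{7/4}$. The same bound holds for $H=\int_0^1G^\mu\circ\Phi^\mu\,d\mu$ on the fluid domain of $X$. On the surface of the fiber around $X$, \eqref{slip} gives
\[ H(x)=v\big(s^1(\Phi^1x)\big)-v\big(s^0(x)\big). \]
With $U_v$ the minimizer for $X$, the field $U=(U_v+H)\circ(\Phi^1)^{-1}$ therefore has trace $v(s)$ on the fiber around $Y$. Changing variables and using $\dive U_v=0$, we find
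\[ \|\cE(U)\|_{L^2}\le\|\cE(U_v)\|_{L^2}+Cd\|\nabla U_v\|_{L^2}+C\|\nabla H\|_{L^2},\qquad\|\dive U\|_{L^2}\lesssim d\|\nabla U_v\|_{L^2}+\|\nabla H\|_{L^2}. \]
By \eqref{test}, \eqref{lower} and \eqref{upper},
\[ |v|_Y\le|v|_X+Cd|v|_X+C\epsilon\lambda^{1/2}d\|v\|_{7/4}\le|v|_X+Cd\|v\|_{7/4}. \]
Exchanging $X$ and $Y$ proves (R2).

\subsection{Regularity of the force}
Let $X\in\cK$ and $v\in H^2$. The nearest point parameter $s(x)$ satisfies
\[ \nabla s=\frac{X_s(s)}{1-(x-X(s))\cdot X_{ss}(s)},\qquad\nabla\big(\tfrac12\rho^2\big)=x-X(s). \]
The second formula shows that $\Gamma_\epsilon$ is a $C^2$ surface. Since $X\in H^3$, the first shows that $\nabla s\in H^1\cap L^\infty$ near $\Gamma_\epsilon$. Hence $v(s(x))$ is $H^2$ there, and the boundary value of $U_v$ belongs to $H^{3/2}(\Gamma_\epsilon)$.

The minimizer $U_v$ is a weak solution of the Stokes equations, with a pressure $p\in L^2(\Omega_\epsilon)$. Near a $C^2$ boundary with Dirichlet data in $H^{3/2}$, such a solution satisfies $U_v\in H^2$ and $p\in H^1$ \cite[Section IV.5]{Galdi}. Therefore
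\[ f=\lambda\int_0^{2\pi}\big(2\cE(U_v)-p\Id\big)\bm n\,\mathcal J_\epsilon\,d\theta \]
belongs to $L^2(\T)$, and Green's formula gives $a^\St_X(v,w)=\ip fw$ for all $w\in\mathcal V$. This is (R3). By \eqref{dual}, it also gives the last statement of Proposition \ref{prop_law}. \qed

\end{document}
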